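\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Malnormal embeddings into finitely presented\\ simple, complete, co-Hopfian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
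\maketitle

\begin{abstract}
A finitely generated group has solvable word problem if and only if it is a malnormal subgroup of a finitely presented group that is simple, complete and co-Hopfian. This strengthens the recent solution of the Boone--Higman conjecture, and determines when the overgroup in a theorem of Fournier-Facio can be finitely presented. As a consequence, one finitely presented simple overgroup detects which endomorphisms are inner.
\end{abstract}

\section{Introduction}

An endomorphism of a group $G$ \emph{extends} to an overgroup $H$ if it is the restriction of an endomorphism of $H$. Inner automorphisms extend to every overgroup, and Schupp \cite{schupp} showed that they are the only automorphisms that always extend to automorphisms. Answering a question of Bergman \cite{bergman}, Fournier-Facio \cite{ff} found for every $G$ an overgroup to which no non-trivial endomorphism extends, other than the inner automorphisms. We show that, when the word problem allows it, this overgroup can be both simple and finitely presented.

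\begin{thmA}\label{main}
Every finitely generated group $G$ with solvable word problem is contained in a finitely presented simple group $H$ such that a non-trivial endomorphism of $G$ extends to $H$ if and only if it is an inner automorphism.
\end{thmA}

A group is \emph{complete} if its centre is trivial and its automorphisms are inner, and \emph{co-Hopfian} if it is not isomorphic to a proper subgroup. A subgroup $G\leq H$ is \emph{malnormal} if it meets $hGh^{-1}$ trivially whenever $h\notin G$. The overgroup in \cite[Theorem B]{ff} is simple, complete and co-Hopfian, contains $G$ malnormally, and is finitely generated when $G$ is countable. It cannot always be finitely presented, even when $G$ is \cite[Remark 2.2]{ff}. Our main result identifies the exact obstruction.

\begin{thmA}\label{embedding}
A finitely generated group $G$ has solvable word problem if and only if it embeds into a group $H$ such that:
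\begin{enumerate}[(1)]
\item $H$ is simple, complete and co-Hopfian;
\item $G$ is malnormal in $H$;
\item $H$ is finitely presented.
\end{enumerate}
\end{thmA}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{embedding}]
We argue as in \cite{ff}. By (1), every non-trivial endomorphism of $H$ is conjugation by some $h\in H$. If it restricts to an endomorphism of $G\neq 1$, then $hGh^{-1}\leq G$, and (2) gives $h\in G$. The converse is clear.
\end{proof}

Finitely presented simple groups have solvable word problem \cite{kuznetsov}, so the content of Theorem \ref{embedding} is the existence of $H$. If one asks only that $H$ be simple and finitely presented, this is the Boone--Higman conjecture \cite{bh}, which was proved by OpenAI in September 2026 \cite{openai}. The simple groups obtained there are twisted Brin--Thompson groups \cite{bz}, which are never co-Hopfian. Without simplicity, Wagner \cite{wagner} constructed malnormal embeddings into finitely presented groups. Miller and Schupp \cite{ms} constructed embeddings into complete groups, co-Hopfian under a restriction on torsion; see also \cite{bs}. As far as we know, either of co-Hopficity and malnormality alone is a new addition to the Boone--Higman embedding.

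We do not use the theorem of \cite{openai}, so our argument gives another proof of it. We do borrow its central idea, which appears there for monoids and algebras: a presentation that refers to itself through Kleene's recursion theorem, is analysed by calls to strictly shorter words, and leads to a finitely presented mapping torus. In Section \ref{s:W} we carry this out within combinatorial group theory, combining Higman's rope trick \cite{higman} with a relative Rips construction \cite{rips,bo} and a rigidity argument in the style of \cite{ms}. The outcome is a rigid, highly transitive group $W$ that contains $G$ malnormally. In Section \ref{s:H} we pass from $W$ to a simple group without losing either feature. This group is an amalgam acting on two trees, like the lattices of Burger and Mozes \cite{bm}, but the trees are not locally finite and the proof of simplicity is elementary.

\section{The ingredients}\label{s:tools}

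From now on $G$ is a finitely generated group with solvable word problem. We use Bass--Serre theory freely \cite{serre}, together with the following embedding theorem.

\begin{theorem}[Birget--Olshanskii--Rips--Sapir]\label{bors}
Every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem.
\end{theorem}

\begin{proof}[About the proof]
Apply \cite[Theorem 1.1]{bors} with a recursive superadditive time bound. The overgroup then has a recursive isoperimetric function, hence solvable word problem.
\end{proof}

\subsection{Small cancellation}

Let $x$ and $y$ generate cyclic groups of orders $3$ and $7$. A \emph{block} is a word $(xy)^nxy^2xy^3$ with $n\geq 2$, and a \emph{positive word} is a product of blocks. No two syllables of a positive word are mutually inverse. Let $\Pi$ be the free product of $\gen x$, $\gen y$ and finitely many further factors, each with a fixed finite set of non-trivial generators. We write $|\cdot|$ for syllable length.

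\begin{definition}
Let $\cR\subset\Pi$ be a finite set of cyclically reduced words, read cyclically, of minimal length $\ell\geq 1000$. It is \emph{good} if the following hold.
\begin{enumerate}[(a)]
\item Each $r\in\cR$ is a product of blocks of length at most $\ell/100$, apart from one \emph{exceptional stretch} of length at most $\ell/100$. This stretch has at most one syllable outside $\gen x\cup\gen y$, which is a generator or the inverse of one.
\item No word of length at least $\ell/100$ occurs at two different places in the cyclic words $r^{\pm1}$, $r\in\cR$.
\end{enumerate}
\end{definition}

Good sets are easy to produce. Let $h_1,\dots,h_m\in\Pi$ each have at most one syllable outside $\gen x\cup\gen y$, as in (a). Define \emph{tails} $T_1,\dots,T_m$ by one of the formulas
\begin{equation}\label{tails}
T_l=\prod_{i=1}^N (xy)^{lN+i}xy^2xy^3,\qquad\qquad T_l=\prod_{i=1}^N z_1z_2^{lN+i},
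\end{equation}
where $z_1,z_2$ are fixed positive words with no block in common. The tails have length of order $N^2$. A subword longer than a suitable constant times $N$ contains a complete run of $xy$'s, respectively of $z_2$'s, and the length of that run determines its position. So for large $N$ the cyclic reductions of the words $h_lT_l$ form a good set, with $\ell$ as large as we like.

A good set satisfies $C'(1/50)$ over $\Pi$. By Greendlinger's lemma \cite[Theorem V.9.3]{ls}, every non-trivial element of $\ncl\cR$ has a subword that is more than $0.9$ of some cyclic word $r^{\pm1}$. By \emph{Dehn's algorithm} we mean repeatedly replacing a subword that is more than $3/4$ of some $r^{\pm1}$ by the inverse of its complement.

\begin{lemma}\label{sc}
Let $\cR$ be good and let $V=\Pi/\ncl\cR$.
\begin{enumerate}[(1)]
\item The factors embed in $V$. A word represents an element of a factor $A$ if and only if Dehn's algorithm turns it into an element of $A$. Applied cyclically to an element of finite order, the algorithm ends in a factor.
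\item If $A_1,A_2$ are factors and $A_1\cap gA_2g^{-1}\neq1$, then $A_1=A_2$ and $g\in A_1$.
\item Suppose that $V=\gen{x,y}$ and that some $r_0\in\cR$ involves only $x$ and $y$. Then $V$ has property FA, and every endomorphism of $V$ is inner or has image in a conjugate of a factor.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first two claims are immediate from Greendlinger's lemma. Suppose that the cyclic algorithm stops at a word $w$ with $|w|\geq2$, and that $w^n=1$ in $V$. Then $w^n$ contains more than $0.9$ of some $r^{\pm1}$. This forces $|w|\leq 3|r|/4$, so the subword is periodic enough to violate (b).

(2) Let $g$ be a shortest word representing an element of the double coset $A_1gA_2$. We prove more: \emph{if $g\neq1$, then $A_1$ and $gA_2g^{-1}$ generate their free product.} Otherwise a word
\[
p_1\,g\,q_1\,g^{-1}\cdots p_k\,g\,q_k\,g^{-1}\qquad(1\neq p_i\in A_1,\ 1\neq q_i\in A_2),
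\]
which is reduced as written, contains more than $0.9$ of some $r^{\pm1}$. Removing the exceptional stretch leaves at most two segments, and no two of their syllables are mutually inverse. Each $p_i$ or $q_i$ is flanked by mutually inverse syllables, so it cannot be interior to a segment. Thus each segment lies in one copy of $g^{\pm1}$, apart from its end syllables. By minimality $g$ contains at most half of any relator. So there are two segments, both longer than $0.38|r|$, and they lie in consecutive copies of $g^{\pm1}$, within $\ell/100+2$ of the syllable separating these. Then they do contain mutually inverse syllables, a contradiction.

(3) Let $V$ act on a tree. Since $x$ and $y$ have prime order, their non-trivial powers have the same fixed subtrees as they do. If these two subtrees were disjoint, ping-pong would give $V=\gen x*\gen y$, contradicting $r_0=1$.

Let $\theta$ be an endomorphism whose image is not conjugate into a factor. By (1), $\theta(x)$ and $\theta(y)$ are non-trivial and lie in conjugates of factors. They satisfy $r_0$, so by the statement proved in (2) we can conjugate them simultaneously into two factors, which are distinct. The word $\theta(r_0)$ is then reduced, and contains more than $0.9$ of some $r^{\pm1}$. Away from the exceptional stretches of $r_0$ and $r$, the two words agree along several complete blocks. Hence $\theta(x)=x^i$ and $\theta(y)=y^j$ for some $i,j$.

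Now compare the sequences of exponents of $y$. In a positive word, the only exponent that repeats consecutively is $1$, and its runs are followed by $2$. In the inverse of a positive word it is $-1$, followed by $-3$. In the image of a positive word it is $j$, followed by $2j$. So $j=1$, and then $i=1$.
\end{proof}

\subsection{Three auxiliary groups}

\paragraph{The group $R$.} By Theorem \ref{bors}, embed $G$ in a finitely presented group $R_0$ with solvable word problem. Let $R$ be the quotient of $R_0*\gen x*\gen y$ by a good set built with the first formula in \eqref{tails}, where the $h_l$ are the generators of $R_0$ and two empty words. Let $z_1,z_2$ be the tails of the empty words. Then $R$ is finitely presented, has solvable word problem, contains $G$, $\gen x$ and $\gen y$, and is generated by $x,y$. The words $z_1,z_2$ are positive, have no block in common, and are trivial in $R$.

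\paragraph{The group $K$.} Number the Turing machines that enumerate words in two letters $\zeta_1,\zeta_2$, at most one word per step. Let $w_{e,n}$ be the output of machine $e$ at step $n$, or the empty word if there is none. In the free group $F_4=F(\zeta_1,\zeta_2,\mu,\nu)$ set
\[
Y_e=\gen{w_{e,n}\,\mu^n\nu\mu^{-n}:n\geq1},\qquad\text{and let}\quad L_e=F_4*_{Y_e}F_4
\]
be the double, with its eight natural generators. It is torsion-free.

\begin{lemma}\label{K}
There are a finitely presented group $K$ with solvable word problem, a constant $\lambda\geq1$, and embeddings $L_e\to K$ computable from $e$, such that word lengths satisfy $|l|_{L_e}\leq\lambda|l|_K$ for all $e$ and all $l\in L_e$.
\end{lemma}

\begin{proof}
Killing $\zeta_1,\zeta_2$ maps the generators of $Y_e$ to a free basis of their image. So an element of $F_4$ has at most one candidate expression in these generators, and membership in $Y_e$ is decidable uniformly in $e$. Hence $Y=\gen{\eta^eY_e\eta^{-e}:e\geq0}$ has decidable membership in $\Phi=F_4*\gen\eta$, and the double $L=\Phi*_Y\Phi$ has solvable word problem.

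Let $\Phi_0=\ast_{e\in\Z}\,\eta^eF_4\eta^{-e}$. The subgroup $\Phi_0*_Y\Phi_0$ of $L$ has each $L_e$ as a free factor, and so retracts onto it. Take a word representing $l\in L_e$ and bring it to reduced form in the double $L$; this does not increase its length. Its syllables then lie in the two copies of $\Phi_0$, and applying the retraction gives $|l|_{L_e}\leq|l|_L$. Now apply Theorem \ref{bors} to $L$.
\end{proof}

\paragraph{The group $D$.} The last group comes from a diagonal argument, as in \cite{br}.

\begin{lemma}\label{D}
There is a non-trivial, finitely generated, torsion-free group $D$ with solvable word problem and no non-trivial homomorphism to $K\times G\times\Z/21$.
\end{lemma}

\begin{proof}
Enumerate the non-trivial homomorphisms $\theta_1,\theta_2,\dots$ from $F(d_1,d_2)$ to this product, and let $w_n=\prod_{i=1}^{100}d_1d_2^{1000n+i}$. One of $w_n$, $w_nd_1$, $w_nd_2$ is not killed by $\theta_n$, and we can compute one. Take it as the $n$-th relator of $D$. This is a $C'(1/6)$ presentation without proper powers, with a computable sequence of relators of increasing length.
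\end{proof}

\section{The permutation group}\label{s:W}

Let $Q_0=F(t,s,a)$ and $Q=Q_0*F(c_1,c_2)$. Let $\Theta\leq\mathrm{Aut}(Q)$ be generated by the inner automorphisms and the Nielsen moves $c_2\mapsto c_2c_1$ and $c_1\mapsto c_1q$, for $q\in\{t,s,a,c_2\}$. Every element of $\Theta$ agrees on $Q_0$ with an inner automorphism of $Q$.

Choose a free group $P=Q*F(b,f_1,f_2,f_3,\dots)$ of finite rank and a surjection $\rho\colon P\to\Theta\times S_3$ such that $\rho|_Q$ is the conjugation action and
\[
\rho(b)=\rho(f_1)=\rho(f_2)=1,\qquad\rho(f_3)=\rho(t).
\]
Put $P_0=\ker\rho$, and let $F$ be the free group on the basis of $P$ with $t$ removed. Let $\chi\colon P\to\Z$ be the exponent sum of $t$. Let $\pi\colon P\to R$ send $c_1,f_1$ to $x$, send $c_2,f_2$ to $y$, and kill the other letters. Note that $(\pi,\chi)$ maps $P_0$ onto $R\times\Z$.

\begin{theorem}\label{W}
There is a finitely presented group $W$ containing $G$ and $P$ such that:
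\begin{enumerate}[(1)]
\item\label{W:mal} $G$ is malnormal in $W$, and meets every conjugate of $P$ trivially.
\item\label{W:trans} $W$ acts faithfully on $W/P$. If $u_1,\dots,u_k\in W\setminus P$ lie in distinct left cosets of $P$, and so do $v_1,\dots,v_k\in W\setminus P$, then some $g\in Q_0$ satisfies $gu_iP_0=v_iP_0$ for all $i$.
\item\label{W:gen} $Q$ normally generates $W$.
\item\label{W:rigid} $W=\gen{V,t}$ with $tVt^{-1}\leq V$, where $V=\gen{x,y}$ has property FA and trivial centraliser. Every embedding $V\to W$ is the restriction of an inner automorphism.
\end{enumerate}
\end{theorem}

The group $W$ will be an ascending HNN extension of a fixed point of an operation $U\mapsto U^+$, which we now define.

\subsection{The operation}

Let $\Sigma$ consist of $x$, $y$, a letter $\tau$, and finitely many non-trivial generators of $K$. Define $\pi\colon F(\Sigma)\to R$ by killing all letters except $x$ and $y$. A \emph{stage} is a pair $(U,S)$, where $U$ is a quotient of $F(\Sigma)$ through which $\pi$ factors and in which no letter is trivial, and $S$ is a subgroup of $U$. The \emph{free stage} is $(F(\Sigma),1)$.

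A \emph{request} is a pair of tuples of the same length, whose entries are words in $\ker\pi\leq F(\Sigma)$. Enumerate all requests computably, with repetitions, so that the $j$-th one
\[
(u_{j,1},\dots,u_{j,k_j};\ v_{j,1},\dots,v_{j,k_j})
\]
has $0\leq k_j\leq j$ and consists of words of length at most $j$. Put $u_{j,0}=v_{j,0}=1$. Say that $j$ is \emph{valid} for $(U,S)$ if the cosets $u_{j,i}S$, $0\leq i\leq k_j$, are distinct, and so are the cosets $v_{j,i}S$.

The operation depends on a decidable set $\cJ$ of positive integers and on a machine $e$. It has three steps.

\paragraph{Step 1: granting requests.} The elements
\[
a_{j,0}=s^jas^{-j}\in Q_0,\qquad a_{j,i}=s^jc_1^i\,b\,c_1^{-i}s^{-j}\in P_0\qquad(j\in\cJ,\ 1\leq i\leq k_j)
\]
freely generate a subgroup $E$ of $F$. Let $U^\flat$ be a copy of $U$, and set
\[
B=\gen{U^\flat,F\mid a_{j,0}\,u_{j,i}^\flat=v_{j,i}^\flat\,a_{j,i}\ \ (j\in\cJ,\ 1\leq i\leq k_j)},\qquad S^+=\gen{S^\flat,F}.
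\]
The maps $\pi$ on $U^\flat$ and on $F$ combine to $\pi\colon B\to R$.

\paragraph{Step 2: the Rips construction.} Extend $\pi$ to $\Pi=B*G*D*\gen x*\gen y$ by killing $D$ and using the inclusions of $G$, $\gen x$, $\gen y$ in $R$. Let $V=\Pi/\ncl\cR$, where $\cR$ is a good set built with the second formula in \eqref{tails} from these words $h_l$:
\begin{itemize}
\item $\gamma^{-1}w_\gamma$ for each generator $\gamma$ of $B$, $G$ or $D$, where $w_\gamma$ is a word in $x,y$ with $\pi(w_\gamma)=\pi(\gamma)$;
\item $x^{-1}z_ix$ and $y^{-1}z_iy$, for $i=1,2$;
\item finitely many defining relators of $R$ in the generators $x,y$.
\end{itemize}
Here $B$ is generated by $\Sigma^\flat$ and the basis of $F$, so we may choose $\cR$ independently of $U$, $\cJ$ and $e$. We take $\ell>32\lambda'$, where $\lambda'$ is $\lambda$ times the larger of the word lengths of $z_1$ and $z_2$.

Let $V_{\mathrm{fin}}$ be the group on the same generators with only the relators $x^3$, $y^7$ and $\cR$. In both $V_{\mathrm{fin}}$ and $V$, the elements $x,y$ generate, and $Z=\gen{z_1,z_2}$ is a normal subgroup with quotient $R$. Thus $Z=\ker\pi$. Let $\cN(\cJ)$ be the set of words in $\zeta_1,\zeta_2$ that become trivial under $\zeta_i\mapsto z_i$ in the group $V$ obtained from the free stage. This set is recursively enumerable, uniformly in an algorithm for $\cJ$.

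\paragraph{Step 3: the rope trick.} Define $\psi$ on the generators of $L_e$ by sending $\zeta_1,\zeta_2$ in the first copy of $F_4$ to $z_1,z_2$, and the other six generators to $1$. Set
\[
U^+=\gen{V,K,\tau\mid [K,z_1]=[K,z_2]=1,\ \ \tau l\tau^{-1}=l\,\psi(l)\text{ for the generators $l$ of }L_e}.
\]
This group is generated by $\Sigma$, and $\pi$ factors through it.

\begin{lemma}\label{structure}
Suppose that machine $e$ enumerates $\cN(\cJ)$, and that every $j\in\cJ$ is valid for $(U,S)$.
\begin{enumerate}[(1)]
\item We have $B=B_0*_EF$, where $B_0=U^\flat*F(g_j:j\in\cJ)$ and $a_{j,i}$ is identified with $(v_{j,i}^\flat)^{-1}g_ju_{j,i}^\flat$. The subgroup $S_0=\gen{S^\flat,E}$ of $B_0$ is $S^\flat*E$, and no letter $g_j$ cancels when one of its reduced words is expanded. Moreover $S^+=S_0*_EF=S^\flat*F$ and $S^+\cap U^\flat=S^\flat$.
\item The group $U^+$ is an HNN extension of $U^-=V*_Z(K\times Z)$, whose associated subgroups are $L_e$ and the graph of a homomorphism $\psi\colon L_e\to Z$.
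\item The pair $(U^+,S^+)$ is a stage, and $U^\flat\leq B\leq V\leq U^+$. The edge groups in (1) and (2) lie in $\ker\pi$.
\item If $(U,S)$ is the free stage, then $U^+$ is finitely presented.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a word in $S^\flat$ and the elements $(v_{j,i}^\flat)^{-1}g_ju_{j,i}^\flat$, two letters $g_j^{\pm1}$ can only cancel across a copy of $u_{j,i}hu_{j,i'}^{-1}$ or $v_{j,i}hv_{j,i'}^{-1}$, with $h\in S$. By validity this element is trivial only if $i=i'$ and $h=1$. The rest follows from normal forms.

(2) The two copies of the $n$-th generator of $Y_e$ are sent by $\psi$ to $w_{e,n}(z_1,z_2)$ and to $1$. These are equal, because $V$ is a quotient of the group used to define $\cN(\cJ)$. So $\psi$ is a homomorphism.

(3) This follows from (1), (2) and Lemma \ref{sc}.

(4) Replace $V$ by $V_{\mathrm{fin}}$ in the presentation of $U^+$, which makes it finite. Conjugating the two copies of the $n$-th generator of $Y_e$ by $\tau$ shows that $w_{e,n}(z_1,z_2)=1$ still holds. The kernel of $V_{\mathrm{fin}}\to V$ lies in $Z$, so it consists of such words. Hence the finite presentation also defines $U^+$.
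\end{proof}

The key point is that questions about $U^+$ reduce to strictly shorter questions about $U$.

\begin{lemma}\label{contraction}
There is an algorithm that takes $e$ and a word $w$ of length $n$ in $\Sigma$, and asks questions of two kinds: whether a word of length less than $n$ is trivial in $U$ or lies in $S$, and whether an integer $j<n/2$ lies in $\cJ$. It halts whatever the answers are. Under the hypotheses of Lemma \ref{structure}, and given correct answers, it decides whether $w$ is trivial in $U^+$ and whether it lies in $S^+$.
\end{lemma}

\begin{proof}
We undo the three steps in turn, computing reduced forms. The bounds below do not depend on the answers being correct.

\emph{From $U^+$ to $V$.} Killing $Z$ and killing $K$ give an embedding $U^-\to(R*K)\times V$, which we write $u\mapsto(\bar u,\hat u)$. An element $u$ lies in $L_e$ if and only if $\bar u\in L_e$ and $\hat u=1$. It lies in the graph of $\psi$ if and only if $\bar u\in L_e$ and $\hat u=\psi(\bar u)$. It lies in $V$ if and only if $\bar u\in R$.

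Apply Britton reduction to $w$. A pinch preserves $\bar u$, and replaces $\hat u$ by $\psi(\bar u)$ or $1$. So for a syllable coming from $m$ letters of $w$, the element $\bar u$ is represented by a word of length at most $m$. By Lemma \ref{K} we can decide whether $\bar u\in L_e$, and if so write $\psi(\bar u)$ as a word of length at most $\lambda'm$ in $x,y$. Inductively $\hat u$ also has length at most $\lambda'm$. It therefore suffices to decide whether words in $x,y$ of length at most $n_1=2\lambda'n$ are trivial in $V$ or lie in $S^+$.

\emph{From $V$ to $B$.} Apply Dehn's algorithm, using the word problems of $G$ and $D$. Each replacement removes more than $\ell/2$ syllables and introduces at most one generator of $B$. So at most $2n_1/\ell$ such generators ever appear, and if none does there is nothing to ask. By Lemma \ref{sc}(1), we only need to know whether certain $B$-syllables are trivial, equal a given generator or its inverse, or lie in $S^+$. These questions concern words in $B$ of length at most $n_2=4n_1/\ell<n/4$.

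\emph{From $B$ to $U$.} Split such a word into syllables in $F$ and in $B_0$. Whenever there are several syllables and one lies in $E$, rewrite it in the other factor and merge it with its neighbours. Let the \emph{mass} of a syllable be the number of original letters it accounts for, so that masses add under merging. We claim that a syllable of mass $m$ always has the following form.
\begin{itemize}
\item In $F$, it is a word whose prefixes have $s$-exponent sum between $-m$ and $m$.
\item In $B_0$, it is a word $u_0g_{j_1}^{\pm1}u_1\cdots g_{j_r}^{\pm1}u_r$ in which no $g_j$ cancels, every $j_i\leq m$, and every $u_i$ is a word of length at most $2m$ in $\Sigma^\flat$.
\end{itemize}
Merging preserves these forms. For the second, this is because after each cancellation of letters $g_j$ we discard the trivial word between them, so the new junction is a product of one word from each side. Rewriting preserves them too. Indeed, a syllable of either form that lies in $E$ is a product of elements $a_{j,i}^{\pm1}$ with $j\leq m$, and the words of request $j$ have length at most $j$.

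To test whether an $F$-syllable lies in $E$, we only need $\cJ\cap[1,m]$. To test whether a $B_0$-syllable lies in $E$ or in $S_0$, we use Lemma \ref{structure}(1). We try all the ways of assigning an index $i$ to each letter $g_j$, and ask whether each $u_l$, multiplied by the at most two adjacent request words, is trivial or lies in $S$. These words have length at most $4m\leq4n_2<n$. Finally, the reduced form tells us whether the word is trivial, and the word lies in $S^+=S_0*_EF$ if and only if all of its $B_0$-syllables lie in $S_0$.
\end{proof}

\subsection{The fixed point}

For each $e$ we define procedures $\Phi_k(w)$, which answer the questions ``is $w$ trivial?'' and ``is $w$ in $S$?'', together with a set $\cJ_e$.
\begin{itemize}
\item $\Phi_0$ gives the correct answers for the free stage.
\item $\Phi_{k+1}$ runs the algorithm of Lemma \ref{contraction}, taking its answers from $\Phi_k$ and $\cJ_e$.
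\item $j\in\cJ_e$ if and only if no $\Phi_k$ with $k\leq2j+1$ places in $S$ one of the words $u_{j,i}^{-1}u_{j,i'}$ or $v_{j,i}^{-1}v_{j,i'}$ with $i\neq i'$.
\end{itemize}
Evaluating $\Phi_k(w)$ only calls these procedures on words shorter than $w$. So the recursion terminates, and $\cJ_e$ is decidable uniformly in $e$. By induction on the length $n$ of $w$, the answer $\Phi_k(w)$ is the same for all $k>n$. Hence the restriction $k\leq2j+1$ can be dropped from the definition of $\cJ_e$.

By Kleene's recursion theorem, there is an $e$ such that machine $e$ enumerates $\cN(\cJ_e)$. Fix this $e$, and put $\cJ=\cJ_e$. Let $(U_{(k)},S_{(k)})$ be the result of applying the operation $k$ times to the free stage.

We claim that this is a stage for which $\Phi_k$ is correct and every $j\in\cJ$ is valid. Validity follows from correctness, by the definition of $\cJ$. Correctness holds for $k=0$, and the claim for $k$ gives correctness for $k+1$ by Lemmas \ref{structure} and \ref{contraction}.

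In general $U^+$ is obtained from $U_{(1)}$ by imposing $w^\flat=1$ for all words $w$ that are trivial in $U$, and $S^+$ is generated by $S^\flat$ and $F$. So the operation is monotone and commutes with direct limits. The stages above therefore form a direct system, and its limit $(U,S)$ satisfies $(U^+,S^+)=(U,S)$. Moreover $\cJ$ is exactly the set of requests that are valid for $(U,S)$. From now on $B$, $V$ and $U^-$ refer to this fixed point. By Lemma \ref{structure}, the map $\varphi(u)=u^\flat$ is an injective endomorphism of $U$, with
\[
\varphi(U)\leq B\leq V\leq U,\qquad\pi\varphi=\pi,\qquad S=\varphi(S)*F,\qquad\varphi^{-1}(S)=S.
\]

Write $\|u\|$ for the minimal length of a word in $\Sigma$ representing a conjugate of $u$.

\begin{lemma}\label{descent}
Let $u\in U^-$ have finite order, and suppose that $\hat u$ is conjugate in $V$ to $\varphi(u')$, where $u'\neq1$. Then $\|u'\|<\|u\|$.
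\end{lemma}

\begin{proof}
Run the reductions of Lemma \ref{contraction} cyclically on a word realising $n=\|u\|$; the same bounds apply. The first reduction gives an element $u_1\in U^-$ conjugate to $u$, where $\hat u_1$ has length at most $n_1$. Since $L_e$ is torsion-free, $u$ and $u_1$ are conjugate in $U^-$, so $\hat u_1$ is conjugate to $\varphi(u')$ in $V$. By Lemma \ref{sc}, the second reduction gives an element of $B$ of length at most $n_2$, which is conjugate to $\varphi(u')$ in $B$. Since $F$ is torsion-free, the third gives a single $B_0$-syllable conjugate to $\varphi(u')$ in $B_0$. In its normal form in $B_0$, the middle term is conjugate to $\varphi(u')$ in $\varphi(U)$, and has length at most $2n_2<n$ in $\Sigma^\flat$.
\end{proof}

\subsection{The ascending HNN extension}

\begin{proof}[Proof of Theorem \ref{W}]
Let $W=\gen{U,t\mid tut^{-1}=\varphi(u)}$. The finitely many relations of $U_{(1)}$, together with $tut^{-1}=u^\flat$ for $u\in\Sigma$, imply the relations of each $U_{(k)}$ by induction. So $W$ is finitely presented.

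The group $S$ is generated by the subgroups $\varphi^n(F)$, $n\geq0$, and is their free product because $S=\varphi(S)*F$. Hence $\gen{t,F}\leq W$ is a copy of $P$, and $P\cap U=S$ because $\varphi^{-1}(S)=S$. The maps $\pi$ and $\chi$ extend to $W$, and $\ker\chi=\bigcup_nt^{-n}Ut^n$.

\emph{Proof of \eqref{W:mal}.} An element outside $\ker\pi$ fixes no edge in the Bass--Serre trees of the splittings in Lemma \ref{structure}. Together with Lemma \ref{sc}(2), this gives the following, for $g\in U$ and $\pi(u)\neq1$.
\begin{equation}\label{rigidconj}
\text{If $u$ and $gug^{-1}$ both lie in $V$, $B$, $B_0$ or $\varphi(U)$, then so does $g$.}
\end{equation}
Let $\Gamma$ be one of $G$, $\gen x$, $\gen y$, so that $\pi$ is injective on $\Gamma$. Suppose that $w\in W$ conjugates $1\neq\gamma\in\Gamma$ to $\gamma'\in\Gamma$. Write $w=t^{-i}gt^j$ with $g\in U$ and $i,j\geq0$ as small as possible. Then $g\varphi^j(\gamma)g^{-1}=\varphi^i(\gamma')$. If $i,j\geq1$, then $g\in\varphi(U)$ by \eqref{rigidconj}, contradicting minimality. In any case $g\in V$, so Lemma \ref{sc}(2) gives $i=j=0$ and $g\in\Gamma$. Thus $\Gamma$ is malnormal in $W$.

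If $1\neq\gamma\in G$ is conjugate into $P$, then some $\varphi^n(\gamma)$ is conjugate in $U$ to an element $h\in S$. Take $n$ minimal. By \eqref{rigidconj} and Lemma \ref{sc}(2), we have $n\geq1$ and the conjugation takes place in $B$. So $h\in S_0*_EF$ is elliptic, and after conjugating it within $S$ we may assume that $h\in S_0$. The conjugation now takes place in $B_0$. Since letters $g_j$ do not cancel in $S_0=\varphi(S)*E$, the element $h$ is conjugate within $S_0$ into $\varphi(S)$. By \eqref{rigidconj}, $\varphi^{n-1}(\gamma)$ is conjugate in $U$ into $S$, a contradiction.

\emph{Proof of \eqref{W:trans}.} A non-trivial normal subgroup of $W$ contained in $P$ would meet $\ker\chi$, and so contain some $1\neq h\in S$. Then $xhx^{-1}\in P\cap U=S\leq B$, contradicting Lemma \ref{sc}(2). So the action is faithful.

Given the $u_i$ and $v_i$, multiply them on the right by elements of $P_0$ so that they are killed by $\pi$ and $\chi$. Then conjugate them into $U$ by a power of $t$; this is harmless, since $t$ normalises $Q_0$, $P$ and $P_0$. They now form a valid request $j\in\cJ$. The relations of Step 1 show that $g=t^{-1}a_{j,0}t$ works.

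\emph{Proof of \eqref{W:gen}.} Work modulo the normal closure of $Q$, where $\varphi(u)=u$ for $u\in U$. Let $U_\pi$ be the kernel of $\pi$ on $U$. For any $u,v\in U_\pi\setminus S$, the request $(u;v)$ is valid, and its relation becomes $u=vb$. So all elements of $U_\pi\setminus S$ have the same image. They include $\tau$ and $\tau^2$, so this image is trivial, and hence all of $U_\pi$ is killed. What remains is a quotient of $R$, generated by the images of $c_1,c_2\in Q$.

\emph{Proof of \eqref{W:rigid}.} We have $tUt^{-1}\leq V\leq U$, and $V$ has property FA by Lemma \ref{sc}(3). Its centraliser is trivial, because $\gen x$ and $\gen y$ are malnormal in $W$. As $V$ is generated by two torsion elements, the image of an embedding $V\to W$ is conjugate into $U$. So it is enough to prove that \emph{every homomorphism $\theta\colon V\to U$ that is non-trivial on $D$ is conjugate in $U$ to $\varphi^n|_V$, for some $n\geq0$.}

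By Lemma \ref{D} we have $\theta(x)\neq1$, and we use induction on $\|\theta(x)\|$. By property FA we may assume that $\theta(V)$ lies in $V$ or in $K\times Z$. Let $\hat\theta\colon V\to V$ be the composite of $\theta$ with $u\mapsto\hat u$. It is non-trivial on $D$, since $D$ has no non-trivial homomorphism to $K$.

Suppose that $\hat\theta$ is not inner. By Lemma \ref{sc}(3) its image is conjugate into a factor. This factor is not $G$, $\gen x$ or $\gen y$, by Lemma \ref{D}, and it is not $D$, which is torsion-free. So it is $B$, and by property FA the image is conjugate into $\varphi(U)$. Thus $\hat\theta$ is conjugate in $V$ to $\varphi\theta'$, where $\theta'\colon V\to U$ is non-trivial on $D$. By Lemma \ref{descent}, the inductive hypothesis applies to $\theta'$.

In all cases, then, $\hat\theta$ is conjugate in $U$ to some $\varphi^n|_V$. In particular its image is not contained in $Z=\ker(\pi|_V)$. So $\theta(V)$ does not lie in $K\times Z$, and $\theta=\hat\theta$.
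\end{proof}

\section{The simple group}\label{s:H}

Let $X=W/P$, with base point $o=P$. We call its points \emph{labels}. Let $P$ act on $J=Q^3$ through $\rho$, with $\Theta$ acting diagonally and $S_3$ permuting the coordinates. Set
\[
A=W*_P(J\rtimes P)=M\rtimes W,\qquad M=\mathop{\ast}_{\xi\in X}J_\xi,\qquad J_{wo}=wJw^{-1}.
\]
The set $X$ is infinite, so any finite subset can be moved off $o$. Theorem \ref{W}\eqref{W:trans} therefore gives the following.
\begin{itemize}
\item[$(*)$] Let $\xi_1,\dots,\xi_k$ be distinct labels, and let $w_1,\dots,w_k\in W$ be such that the labels $w_i\xi_i$ are distinct. Then a single $w\in W$ acts as $w_i$ on $J_{\xi_i}$, for all $i$.
\end{itemize}
In particular $P_0$, like $Q_0$, is highly transitive on $X\setminus\{o\}$.

Let $M_*$ be the free product of the $J_\xi$ with $\xi\neq o$, and let
\[
C=M\rtimes Q=(J\rtimes Q)*_Q(M_*\rtimes Q).
\]
This group is finitely generated, since $Q$ is transitive on $X\setminus\{o\}$. Identify $J\rtimes Q$ with $Q^4$, so that $J=Q^3\times1$ and $Q$ is the diagonal. The shift $\sigma(q_1,q_2,q_3,q_4)=(q_2,q_3,q_4,q_1)$ fixes the diagonal, so it extends to an automorphism $\sigma$ of $C$ that is the identity on $M_*\rtimes Q$. Let $A'$ be a second copy of $A$, whose elements and subgroups we mark with primes. Define
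\[
H=\gen{A,A'\mid c=\sigma(c)'\ \ (c\in C)}=A*_CA'.
\]
Since $A$ is finitely presented and $C$ is finitely generated, $H$ is finitely presented.

\subsection{A second tree}

For $m\in M$ write $\sigma^{\pm1}(m)=\sigma_\pm(m)\,\omega_\pm(m)$, with $\sigma_\pm(m)\in M$ and $\omega_\pm(m)\in Q$. The maps $\sigma_\pm$ are mutually inverse permutations of $M=C/Q$. Let $\pr\colon M\to J$ be the retraction killing $M_*$; it commutes with $\sigma_\pm$ and with the action of $P$. Then $\omega_+(m)$ and $\omega_-(m)$ are the first and third coordinates of $\pr(m)$.

Let $\cT$ be the Bass--Serre tree of $W*_P(J\rtimes P)$. Its vertices are the elements $m\in M$ and the cosets $mJ_\xi$, and each coset is joined to its elements. We say that $mJ_\xi$ has label $\xi$. The definition of $\sigma$ gives
\begin{equation}\label{local}
\sigma_\pm(mJ_\xi)=\sigma_\pm(m)\,J_{\omega_\pm(m)\xi},
\end{equation}
so $\sigma_\pm$ are automorphisms of $\cT$ fixing the vertex $1$. Letting $a'\in A'$ act as $\sigma_-\,a\,\sigma_+$ defines an action of $H$ on $\cT$.

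For an automorphism $\gamma$ of $\cT$ preserving $M$, define its \emph{local action} $\gamma_m\in\mathrm{Sym}(X)$ at $m\in M$ by $\gamma(mJ_\xi)=\gamma(m)J_{\gamma_m\xi}$. Then $(\gamma\delta)_m=\gamma_{\delta(m)}\delta_m$. The local action of $w\in W$ is $w$ everywhere, and that of $\sigma_\pm$ at $m$ is $\omega_\pm(m)$.

A \emph{run} is a product $\varrho=\sigma_\pm p_{n-1}\sigma_\pm\cdots p_1\sigma_\pm$, with $n\geq1$, any signs, and $p_i\in P\setminus Q$. Its local action $\varrho_m$ lies in $P$ and depends only on $\pr(m)$.

\begin{lemma}\label{run}
For every run $\varrho$ and every label $\xi\neq o$, the set $\{\varrho_m^{-1}\xi:m\in J\}$ is infinite.
\end{lemma}

\begin{proof}
For $g\in Q_0$, consider the elements $c\,(g^{k_1},g^{k_2},g^{k_3})\,c^{-1}\in J$, where $c\in Q$ and $k_1,k_2,k_3,0$ are distinct. Both $\sigma_\pm$ and the elements of $P$ send such an element to another one, and the new $c$ and $k_i$ do not depend on $g$. For $P$, this uses that $\Theta$ acts on $Q_0$ by conjugations. So for $m=(g,g^2,g^3)$ we get
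\[
\varrho_m^{-1}=d_0\,g^{l_1}d_1\,g^{l_2}\cdots d_{n-1}\,g^{l_n}d_n,
\]
where the $l_i\neq0$ and the $d_i\in P$ do not depend on $g$. For $0<i<n$ the element $d_i$ is outside $Q$. Thus it has infinite order, and moves infinitely many labels.

Apply this word to $\xi$, from right to left, defining $g$ as we go. Each letter $g^{\pm1}$ sends the current label to one not used before. If the next letter is $d_i$ with $0<i<n$, choose this new label so that its image under $d_i$ is different from it and also unused. The final label can be made to avoid any given finite set. We have defined a finite partial injection of $X\setminus\{o\}$, and some $g\in Q_0$ realises it.
\end{proof}

\begin{lemma}\label{faithful}
The group $H$ acts faithfully on $\cT$.
\end{lemma}

\begin{proof}
Since $MQ=C=M'Q$, we have $H=M\gen{W,W'}$. Both $W$ and $W'$ fix the vertex $1$, so an element acting trivially lies in $\gen{W,W'}$. The group $W$ acts faithfully, since it does so on $X$. Any other element of $\gen{W,W'}$ acts as a product of at least one map $\sigma_\pm$ and elements of $W$, in which consecutive maps $\sigma_\pm$ are separated by elements of $W\setminus Q$. After conjugating, we can write this product as $\gamma_r$, where
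\[
\gamma_0=1,\qquad\gamma_i=w_i\varrho_i\gamma_{i-1}\quad(1\leq i\leq r),
\]
the $\varrho_i$ are runs, and $w_i\in W$ lies outside $P$ for $i<r$. We must show that $\gamma_r\neq1$.

For $1\leq i\leq r$ we construct a coset $v_i$ such that $\gamma_{i-1}v_i$ has label $o$, while $\gamma_lv_i$ does not for $l<i-1$. Start with $v_1=J_o$, and suppose that $v_i$ is given. The map $\pr$ is constant on a coset whose label is not $o$. So for $l\leq i-1$, the local action of $\gamma_l$ at $m\in v_i$ is an element $g_l\in W$ independent of $m$. On the other hand,
\begin{equation}\label{vary}
(\gamma_i)_m=w_i\,(\varrho_i)_{\kappa}\,g_{i-1},\qquad\kappa=\pr(\gamma_{i-1}m),
\end{equation}
and $\kappa$ ranges over all of $J$ as $m$ ranges over $v_i$. If $i<r$ then $w_i^{-1}o\neq o$. By Lemma \ref{run}, we can choose $m$ so that $\xi=(\gamma_i)_m^{-1}o$ differs from every $g_l^{-1}o$. Then $v_{i+1}=mJ_\xi$ is as required.

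For $i=r$, formula \eqref{vary} and Lemma \ref{run} show that the local action of $\gamma_r$ is not constant. So $\gamma_r\neq1$.
\end{proof}

\subsection{Simplicity}

Let $N$ be a non-trivial normal subgroup of $H$. We show that $N=H$ in three steps.

\begin{lemma}\label{meets}
We have $N\cap M\neq1$.
\end{lemma}

\begin{proof}
The action of $M$ on $\cT$ is faithful and minimal, and has no fixed end or invariant line. As is standard, these properties pass to non-trivial normal subgroups, and imply that the centraliser in $\mathrm{Aut}(\cT)$ is trivial. So every non-trivial subnormal subgroup $I$ of $M$ has trivial centraliser in $\mathrm{Aut}(\cT)$. It follows that $I$ meets every non-trivial normal subgroup of $M$: otherwise, at the first term of a subnormal series for $I$ where the intersection becomes trivial, we would find two commuting non-trivial subnormal subgroups.

Let $1\neq\gamma\in N$. A path in the Bass--Serre tree of $A*_CA'$ gives a sequence $M=M_0,M_1,\dots,M_n=\gamma^{-1}M\gamma$ of conjugates of $M$ and $M'$. Each $M_i\cap M_{i+1}$ is conjugate to $M\cap M'=\ker\omega_+$, so it is non-trivial and normal in both $M_i$ and $M_{i+1}$. By induction, $I_i=M_0\cap\dots\cap M_i$ is non-trivial, and subnormal in both $M_0$ and $M_i$. By Lemma \ref{faithful}, some $m\in I_n$ does not commute with $\gamma$. Then $1\neq\gamma m\gamma^{-1}m^{-1}\in N\cap M$.
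\end{proof}

\begin{lemma}\label{reveal}
The subgroup $N$ contains an element $mq$ or $m'q$, with $m\in M$ and $1\neq q\in Q$.
\end{lemma}

\begin{proof}
Suppose not, so that $N\cap C\leq M\cap M'$. Let $\Omega$ be the set of non-trivial $m\in M$ such that $m\in N$ or $m'\in N$. It is non-empty by Lemma \ref{meets}. Recall that $m=\sigma_+(m)'\omega_+(m)$ and $m'=\sigma_-(m)\omega_-(m)$ in $H$. So for each $m\in\Omega$ there is a sign $\varepsilon$ such that every $W$-conjugate $\tilde m$ of $m$ satisfies
\[
\omega_\varepsilon(\tilde m)=1,\qquad\sigma_\varepsilon(\tilde m)\in\Omega.
\]
Any given syllable of $m$ can be moved by $W$ to an element of $J_o$ on which $\omega_\varepsilon$ is non-trivial, since $P$ permutes the coordinates of $J$ transitively. Hence every label occurring in $m$ occurs at least twice.

Among the elements of $\Omega$ of some fixed syllable length $n$, choose $m=m_1\cdots m_n$ with as many distinct labels as possible. Let $\xi_l$ be the label of $m_l$, and choose $i<j$ with $\xi_i=\xi_j$ and $j-i$ minimal. Then $j>i+1$, and $\xi_{i+1}$ occurs exactly once between positions $i$ and $j$. Conjugating by $W$, we may assume that $\xi_{i+1}=o$ and $\omega_\varepsilon(m_{i+1})\neq1$.

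By \eqref{local}, the element $\sigma_\varepsilon(m)\in\Omega$ has $n$ syllables, with labels $q_l\xi_l$, where $q_l=\omega_\varepsilon(m_1\cdots m_{l-1})$. Note that $q_i^{-1}q_j=\omega_\varepsilon(m_{i+1})\neq1$. Conjugating $m$ by $P_0$ does not change the $q_l$, and lets us move the labels other than $o$ to any distinct points of $X\setminus\{o\}$. Move $\xi_i$ to a point that is not fixed by $q_i^{-1}q_j$. Then place the remaining labels one at a time, so that $\xi_k\neq\xi_l$ implies $q_k\xi_k\neq q_l\xi_l$. As $q_i\xi_i\neq q_j\xi_j$, the element $\sigma_\varepsilon(m)$ has more distinct labels than $m$, a contradiction.
\end{proof}

\begin{lemma}\label{simple}
We have $N=H$.
\end{lemma}

\begin{proof}
Suppose that $mq\in N$ as in Lemma \ref{reveal}; the other case is the same. Since $q$ has infinite order, it moves a label $\xi$ that does not occur in $m$. For every $k\in J_\xi$ we have
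\[
k\equiv m\,(qkq^{-1})\,m^{-1}\pmod N,
\]
and the label $\xi$ does not occur on the right. By $(*)$, we can conjugate this congruence by an element of $W$ that fixes the right-hand side and acts on $J_\xi\cong J$ as any prescribed $\theta\in\Theta\times S_3$. So $N$ contains all the elements $k^{-1}\theta(k)$. The Nielsen moves in $\Theta$ show that these generate $J_\xi$. Hence $M\leq N$.

Since $J_\eta=J_\eta'$ for $\eta\neq o$, we also get $M'\leq N$. As $\omega_+$ is surjective, it follows that $Q\leq N$. By Theorem \ref{W}\eqref{W:gen}, $N$ contains $W$ and $W'$, so $N=H$.
\end{proof}

\subsection{Endomorphisms}

\begin{lemma}\label{centralisers}
\begin{enumerate}[(1)]
\item If $w\in W$ is not conjugate in $W$ into $P$, and $h\in H$ satisfies $hwh^{-1}\in W$, then $h\in W$.
\item The centralisers in $H$ of $V$ and of $Q$ are trivial, and that of $P_0$ is $J$.
\end{enumerate}
The same statements hold with primes.
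\end{lemma}

\begin{proof}
(1) The retraction $A\to W$ maps $C$ into $P$. So $w$ fixes no edge in the Bass--Serre tree of $A*_CA'$, which gives $h\in A$. It fixes no edge of $\cT$ either, which gives $h\in W$.

(2) For $V$, apply (1) to $x$ and use Theorem \ref{W}\eqref{W:rigid}. Next, the edges at the vertex $A$ of the Bass--Serre tree of $A*_CA'$ form the $W$-set $W/Q$. The only label fixed by $Q$ or by $P_0$ is $o$, so if one of them fixes $wQ$, then $w\in P$. Now $Q$ is a free factor of $P$, and $P_0$ is normal in $P$ and not contained in $Q$. So $P_0$ fixes only the vertex $A$. Likewise $Q$ fixes only the edge $C$ at $A$, and symmetrically at $A'$. Thus both centralisers lie in $A$.

If $mw$ centralises $Q$ or $P_0$, with $m\in M$ and $w\in W$, then so do $w$ and $m$. The element $w$ fixes $o$, so it lies in the free group $P$ and is trivial. The labels of $m$ are fixed by $Q$ or $P_0$, so $m\in J$. Finally, $P_0$ centralises $J$, while $Q$ centralises no non-trivial element of $J$.
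\end{proof}

\begin{lemma}\label{equivariant}
The identity is the only injective endomorphism of $J$ that commutes with the action of $P$.
\end{lemma}

\begin{proof}
Each of the nine components of such an endomorphism is a homomorphism $f\colon Q\to Q$ that commutes with conjugations. So $q^{-1}f(q)$ centralises the normal subgroup $f(Q)$ for all $q$, and $f$ is trivial or the identity. The images of distinct factors commute, so at most one factor maps non-trivially to each coordinate. By injectivity the endomorphism is a permutation of the coordinates. It commutes with $S_3$, so it is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
Necessity is Kuznetsov's theorem \cite{kuznetsov}. For sufficiency, the group $H$ is finitely presented, and simple by Lemma \ref{simple}. The subgroup $G$ is malnormal by Theorem \ref{W}\eqref{W:mal} and Lemma \ref{centralisers}(1). As $H$ is simple and non-abelian, it remains to show that every injective endomorphism $\beta$ of $H$ is inner.

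Since $V$ has property FA and $J\rtimes P$ is torsion-free, $\beta(V)$ lies in a conjugate of $W$ or $W'$. By Theorem \ref{W}\eqref{W:rigid}, $\beta|_V$ is conjugate to $v\mapsto v$ or to $v\mapsto v'$. The same then holds for $\beta|_W$: indeed $tVt^{-1}\leq V$, and $V$ and $V'$ have trivial centralisers, so $\beta(t)$ is determined by $\beta|_V$. Similarly $\beta|_{W'}$ is conjugate to $w'\mapsto w'$ or to $w'\mapsto w$.

Compose $\beta$ with an inner automorphism so that $\beta|_W$ is equal to $w\mapsto w$ or to $w\mapsto w'$. Then $\beta$ fixes $Q=Q'$ pointwise. So the conjugator appearing in $\beta|_{W'}$ centralises $Q$, and is trivial. Since $\beta$ is injective, it either fixes $W$ and $W'$ pointwise, or exchanges $w$ and $w'$ for all $w\in W$.

By Lemmas \ref{centralisers}(2) and \ref{equivariant}, in the first case $\beta$ also fixes $J$ and $J'$ pointwise, and so it is the identity. In the second case it exchanges $k$ and $k'$ for all $k\in J$. Applying $\beta$ to the relation $c=\sigma(c)'$, for $c\in J\rtimes Q$, then gives $c'=\sigma(c)=\sigma^2(c)'$. This is impossible, because $\sigma$ has order $4$ on $Q^4$.
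\end{proof}

\begin{remark}
Theorem \ref{embedding} has content even for finite $G$. For instance, taking $G=\Z/2$ gives an infinite finitely presented simple group containing an involution whose centraliser has order $2$.
\end{remark}

\end{document}
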